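\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Rc}{\check{R}}
\newcommand{\Pf}{\operatorname{Pf}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[The qKZ equation and the Lorentz mirror model]
{The quantum Knizhnik-Zamolodchikov equation and
logarithmic laws in the Lorentz mirror model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute two non-local observables of the Lorentz mirror model on a cylinder,
for all Yang-Baxter weights and in particular at mirror density $8/9$.
They are obtained by pairing two polynomial solutions of the
quantum Knizhnik-Zamolodchikov equation for the Brauer algebra.
For odd circumference $N$ the density of the infinite trajectory is asymptotic to
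$\pi^2/(2\log N)$, and for even $N$ the mean square winding number is asymptotic to
$\frac14\log N$.
As a consequence, a ray in the plane reaches distance $R$ with probability at least
$(\pi^2/2-o(1))/\log R$.
\end{abstract}

\maketitle

{\small
\noindent{\it 2020 Math. Subj. Class.}
82B23, 60K35, 81R50, 42C05.
}
\medskip

\section{Introduction}

This paper applies a polynomial solution of the quantum Knizhnik-Zamolodchikov (qKZ)
equation to a problem in probability: how far a light ray travels among random mirrors.

The Lorentz mirror model was introduced by Ruijgrok and Cohen \cite{RC}.
Each vertex of $\Z^2$ independently carries a two-sided mirror along one diagonal with
probability $a$, a mirror along the other diagonal with probability $b$,
and no mirror with probability $c$.
A ray moves along the edges and is deflected by the mirrors.
Let $\vartheta(R)$ be the probability that a ray starting at the origin leaves the box $[-R,R]^2$.

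If $c=0$ and $a=b$, the rays are the interfaces of critical bond percolation.
Then $\vartheta(R)$ lies between two negative powers of $R$,
and the scaling limit has recently been identified \cite{OA}.
For $0<c<1$ little has been proved.
It is conjectured that $\vartheta(R)\to0$ (see \cite[\S13.3]{G}).
Field theory and simulations \cite{OP,JRS,NSSO} predict that the decay is very slow,
of order $1/\log R$.
The best lower bound known to us is
$\vartheta(R)\ge 1/(2R+1)$, due to Kozma and Sidoravicius \cite{KS}.
It rests on the fact that a cylinder of odd circumference must carry an infinite trajectory.
Subsequent rigorous work concerns localization lengths on cylinders \cite{Li,Ry}
and high dimensions \cite{EGH}.

We consider the positive weights with $1/c=2/a+2/b$,
for which the model satisfies the Yang-Baxter equation \cite{MNR}.
The isotropic point of this curve is $a=b=4/9$, $c=1/9$.
Define $D_0,D_1,D_2,\ldots=1,1,1,3,7,55,307,\ldots$ by
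\begin{equation}\label{eq:D}
D_{2n}=\det_{0\le i,j<n}\binom{2i+2j+1}{2i},\qquad
D_{2n+1}=\det_{0\le i,j<n}\binom{2i+2j+3}{2i+1},
\end{equation}
and fix a vertical edge of the cylinder $(\Z/N\Z)\times\Z$.
For odd $N$ let $W_N$ be the probability that this edge lies on the infinite trajectory.
For even $N$ let $w$ be the winding number of the closed trajectory through it.
We prove (Theorems \ref{thm:odd}, \ref{thm:even} and \ref{thm:asym}) that
\begin{align*}
W_N&=\frac{D_{N+1}D_{N-1}}{D_N^2}\sim\frac{\pi^2}{2\log N}&&(N\text{ odd}),\\
\mathbb{E}[w^2]&=\frac{D_{N+1}D_{N-1}}{2D_N^2}\sim\frac{\log N}{4}&&(N\text{ even}).
\end{align*}
For the model in the plane this gives (Theorem \ref{thm:plane})
\[
\vartheta(R)\ge\frac{\pi^2/2-o(1)}{\log R}.
\]
This is the predicted order of magnitude.
To our knowledge these are the first proofs of the logarithmic laws expected when rays may cross.
We do not prove the matching upper bound in the plane, nor that $\vartheta(R)\to0$,
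and we say nothing about weights off the curve.

Polynomial solutions of the qKZ equation have a long connection with loop models.
Di Francesco and Zinn-Justin \cite{DZ1} and Kasatani and Pasquier \cite{KP} found solutions
which specialize to stationary laws of models without crossings.
Kasatani and Takeyama \cite{KT} described such solutions as families of polynomials linked by
exchange and cyclic relations, and constructed them from non-symmetric Macdonald polynomials.
When crossings are allowed, the Brauer algebra takes the place of the Hecke algebra.
The corresponding stationary law was studied by de Gier and Nienhuis \cite{GN},
and the polynomial solution is due to Di Francesco and Zinn-Justin \cite{DZ2}
and Knutson and Zinn-Justin \cite{KZ1,KZ2}.
Their theorem, which includes the evaluation of the sum of the components, is our main input.

The argument runs as follows.
We cut the cylinder along a circle. Each half is described by the polynomial solution.
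We glue the halves back except at one edge, and give the two loose ends independent spectral parameters.
The resulting polynomial has low degree in these parameters, and interpolation shows that it
is a product of two Pfaffians.
This settles odd $N$.
Sending the parameter of one column to infinity then yields the winding number for even $N$.
Finally, $1/(NW_N)$ is the square of the value at the origin of an orthonormal polynomial
for the weight $te^{-t}$, which we compare with a Meixner-Pollaczek polynomial.

Gluing two inhomogeneous ground states and interpolating is an idea of
de Gier, Nienhuis and Ponsaing \cite{GNP} and of Ikhlef and Ponsaing \cite{IP}.
The latter obtained a formula of the same shape as ours for a boundary edge of a percolation strip;
see also \cite{Zh}.
Mitra and Nienhuis \cite{MN} conjectured the analogue of $W_N$ for percolation on a cylinder.
Changing the parity of the system by sending a spectral parameter to infinity
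goes back to \cite{DZZ}.

Section \ref{sec:model} sets up the model and recalls the polynomial solution.
The exact formulas are derived in Section \ref{sec:pairing}
and their asymptotics in Section \ref{sec:asym}.
Section \ref{sec:plane} returns to the plane.

\section{The mirror model and the qKZ equation}\label{sec:model}

\subsection{Mirror model}

Call the four edges at a vertex N, E, S and W.
A mirror of type I joins W to S and N to E.
A mirror of type II joins W to N and S to E.
An empty vertex joins W to E and N to S.
In this way the edges are partitioned into {\it trajectories}.
Put $r(v)=(1+v)(2-v)$ and
\[
a(v)=\frac{2(1-v)}{r(v)},\qquad b(v)=\frac{2v}{r(v)},\qquad c(v)=\frac{v(1-v)}{r(v)}.
\]
Then $a+b+c=1$, $r(1-v)=r(v)$, $a(1-v)=b(v)$ and $c(1-v)=c(v)$.
From now on we fix $0<u<1$, and the three states have probabilities $a(u)$, $b(u)$, $c(u)$.
This parametrizes the curve of the introduction, and $u=1/2$ is the isotropic point.

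Consider the cylinder $(\Z/N\Z)\times\Z$.
For even $N$, call a row {\it blocking} if it consists of mirrors of alternating types.
For odd $N$, call it blocking if one vertex is empty and the other $N-1$ carry mirrors of
alternating types.
The only strand which crosses a blocking row is the vertical one through the empty vertex, if there is one.
Almost surely there are infinitely many blocking rows in both directions.
So for even $N$ every trajectory is closed.
For odd $N$ the region between two blocking rows has exactly two exits, which must be joined to each other.
Hence there is exactly one infinite trajectory.

\subsection{Brauer algebra}

A {\it link pattern} of size $N$ is an involution of $\Z/N\Z$ with at most one fixed point.
Let $\mathcal{L}_N$ be the vector space with the link patterns as a basis.
For $i\in\Z/N\Z$ the operator $f_i$ exchanges the sites $i$ and $i+1$.
The operator $e_i$ joins $i$ to $i+1$ and joins their former partners to each other.
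If $i$ or $i+1$ was the fixed point, the partner of the other one becomes the fixed point;
if they were already joined, $e_i$ changes nothing.
We write $\varphi_i:\mathcal{L}_{N-2}\to\mathcal{L}_N$ for the insertion of two new sites
$i,i+1$ joined to each other.

The operators
\[
\Rc_i(v)=a(v)+b(v)e_i+c(v)f_i
\]
satisfy $\Rc_i(v)\Rc_i(-v)=1$ and the Yang-Baxter equation \cite{MNR,DZ2}.
They preserve the sum of the coordinates of a vector, and $\Rc_i(v)\to f_i$ as $v\to\infty$.

\subsection{Polynomial solution}

The first part of the following theorem is the rational qKZ system with zero shift.
It corresponds to the conditions defining a qKZ family in \cite{KT}.

\begin{thm}[\cite{DZ2,KZ1,KZ2}]\label{thm:Psi}
For every even $N$ there is an $\mathcal{L}_N$-valued polynomial $\Psi(z_1,\ldots,z_N)$,
equal to the unique link pattern if $N\le 2$, with the following properties.
\begin{enumerate}
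\item $\Rc_i(z_i-z_{i+1})\Psi(\ldots,z_i,z_{i+1},\ldots)=\Psi(\ldots,z_{i+1},z_i,\ldots)$,
and $\Psi$ is invariant under simultaneous rotation of the sites and the variables.
\item $\Psi$ has degree at most $N-2$ in each variable.
\item If $(z_i,z_{i+1})=(\zeta,\zeta+1)$, then
\[
\Psi(z)=\prod_{k\ne i,i+1}r(z_k-\zeta)\cdot\varphi_i\Psi(\ldots,z_{i-1},z_{i+2},\ldots).
\]
\item The sum of the coordinates of $\Psi$ is
\[
Z(z_1,\ldots,z_N)=\prod_{i<j}\frac{1-(z_i-z_j)^2}{z_i-z_j}\cdot\Pf K,\qquad
K_{ij}=\frac{z_i-z_j}{1-(z_i-z_j)^2}.
\]
\end{enumerate}
\end{thm}

For odd $N=2n+1$, identify link patterns of sizes $N+1$ and $N$ by deleting the last site,
whose partner becomes the fixed point. Set
\[
\Psi(z_1,\ldots,z_N)=\lim_{x\to\infty}(-x^2)^{-n}\,\Psi(z_1,\ldots,z_N,x),
\]
and again let $Z$ be the sum of the coordinates.

\begin{prop}\label{prop:odd}
For odd $N$ the polynomial $\Psi$ satisfies {\rm (1)} and {\rm (3)}, and has degree at most
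$N-1$ in each variable.
For every $N\ge1$ the polynomial $Z$ is symmetric, $Z(-z)=Z(z)$, $|Z(0,\ldots,0)|=D_N$, and
\begin{equation}\label{eq:top}
Z(z_1,\ldots,z_{N-1},x)=(-x^2)^{\lfloor (N-1)/2\rfloor}
\bigl(Z(z_1,\ldots,z_{N-1})+O(1/x)\bigr).
\end{equation}
\end{prop}

\begin{proof}
Since $\Rc_i(v)\to f_i$, the limit defining $\Psi$ does not depend on where the site carrying $x$
is inserted. This gives rotation invariance.
The exchange relations and the degree bound pass to the limit.
So does (3), because $r(x-\zeta)\sim-x^2$.
From (4) we obtain, for $N=2n+1$,
\[
Z=(-1)^n\prod_{i<j}\frac{1-(z_i-z_j)^2}{z_i-z_j}\cdot
\Pf\begin{pmatrix}K&\mathbf{1}\\-\mathbf{1}^{t}&0\end{pmatrix}.
\]
Symmetry, evenness and \eqref{eq:top} are read off from the two Pfaffian formulas.

The coefficient of $z^i{z'}^{j}$ in $(z-z')/(1-(z-z')^2)$ is $(-1)^j\binom{i+j}{i}$ if $i+j$ is odd,
and zero otherwise.
Up to sign, $Z(0,\ldots,0)$ is the Pfaffian of these coefficients with $0\le i,j<N$.
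For odd $N$ the matrix is bordered by $(1,0,\ldots,0)$, which deletes the index $0$.
Separating even and odd indices gives \eqref{eq:D}.
The $D_N$ are positive by \eqref{eq:DH} below.
\end{proof}

Summing the coordinates in (3) gives, for all sizes,
\begin{equation}\label{eq:Zrec}
Z(\zeta,\zeta+1,z)=\prod_k r(z_k-\zeta)\cdot Z(z).
\end{equation}
We also put $\bar\Psi(z)=\Psi(-z)$.
It satisfies (1) with $\Rc_i(z_{i+1}-z_i)$ in place of $\Rc_i(z_i-z_{i+1})$.
It satisfies (3), with the same factor, when $(z_i,z_{i+1})=(\zeta+1,\zeta)$.

Let $N$ be odd. The half-cylinder above a circle of vertical edges joins these edges in pairs,
except for one which goes to infinity, and so it defines a link pattern.
Let $T(u|z)$ be the operator on $\mathcal{L}_N$ which adds a row at the bottom,
with weights $a(u-z_j)$, $b(u-z_j)$, $c(u-z_j)$ in the $j$-th column.
A horizontal reflection exchanges the two types of mirrors, so the corresponding operator for the
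lower half-cylinder is $T(1-u|-z)$.

\begin{lem}\label{lem:T}
We have $T(u|z)\Psi(z)=\Psi(z)$.
If all the weights are non-negative and some blocking row has positive probability, then $1$ is a
simple eigenvalue of $T(u|z)$ and the other eigenvalues have modulus less than $1$.
\end{lem}

\begin{proof}
A blocking row sends all link patterns to the same one, so the second assertion is Doeblin's theorem.
For the first we may assume $N\ge3$.
Moving $z_1$ once around the circle by (1) gives $T(z_1|z)\Psi=\Psi$.
When $0<z_1-z_j<1$ for all $j\neq1$, the eigenvalue $1$ of $T(z_1|z)$ is simple by the second assertion.
By the Yang-Baxter equation $T(u|z)$ commutes with $T(z_1|z)$, and it preserves the sum of the coordinates.
Thus $T(u|z)\Psi=\Psi$ for generic $z$, and hence identically.
\end{proof}

In particular, in the mirror model the link patterns of the two half-cylinders are independent,
and each has the law $\Psi(0)/Z(0)$.

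\section{Pairing of two solutions}\label{sec:pairing}

\subsection{Product formula}

\begin{definition}
Let $\sigma$ and $\tau$ be link patterns of odd sizes $m+p$ and $m+q$, where $p+q=2$.
Identify the last $m$ sites of $\sigma$ with the last $m$ sites of $\tau$, in order,
and call the two remaining sites the legs.
Set $\chi(\sigma,\tau)=0$ if the links join the two legs to each other,
and $\chi(\sigma,\tau)=1$ otherwise. Extend $\chi$ bilinearly.
\end{definition}

For $z=(z_1,\ldots,z_m)$ define
\begin{align*}
G_m(x,y;z)&=\chi\bigl(\Psi(x,z),\bar\Psi(y,z)\bigr)&&(m\text{ even}),\\
\widetilde G_m(y_1,y_2;z)&=\chi\bigl(\Psi(z),\bar\Psi(y_1,y_2,z)\bigr)&&(m\text{ odd}).
\end{align*}

\begin{prop}\label{prop:product}
We have
\begin{align}
G_m(x,y;z)&=Z(x,y,z)\,Z(z),\label{eq:G}\\
\widetilde G_m(y_1,y_2;z)&=r(y_2-y_1)\,Z(y_1,z)\,Z(y_2,z).\label{eq:Gt}
\end{align}
\end{prop}

\begin{proof}
An operator $e_i$ or $f_i$ acting on two identified sites can be moved from one argument of $\chi$
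to the other.
By the exchange relations and $\Rc_i(v)\Rc_i(-v)=1$, both $G_m$ and $\widetilde G_m$ are therefore
symmetric in $z$.
We use induction on $m$. For $m=0$ both sides of \eqref{eq:G} are $1$.
Write $z'=(z_2,\ldots,z_m)$.

Let $m$ be odd.
The functional $\chi$ is unchanged when $f_1$ acts on the two legs, and it is annihilated by $e_1$.
Put $v=y_2-y_1$. Since $a(v)+c(v)=r(-v)/r(v)$, the exchange relation gives
\[
r(v)\,\widetilde G_m(y_2,y_1;z)=r(-v)\,\widetilde G_m(y_1,y_2;z).
\]
As $r(v)$ and $r(-v)$ are coprime, $S=\widetilde G_m(y_1,y_2;z)/r(v)$ is a polynomial.
Its degree in $y_2$ is at most $m-1$, and the same holds for $Z(y_2,z)$.

Now set $y_2=z_1+1$.
Then $\bar\Psi$ joins the second leg to the site carrying $z_1$,
so that this site of the upper pattern becomes a leg. By (3),
\[
\widetilde G_m=r(y_1-z_1)\prod_{k\ge2}r(z_k-z_1)\cdot G_{m-1}(z_1,y_1;z').
\]
Here $r(y_1-z_1)=r(v)$. The induction hypothesis and \eqref{eq:Zrec} give
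\[
S=\prod_{k\ge2}r(z_k-z_1)\cdot Z(y_1,z)\,Z(z')=Z(y_1,z)\,Z(y_2,z).
\]
By symmetry this holds at the $m$ points $y_2=z_k+1$, which proves \eqref{eq:Gt}.

Let $m\ge2$ be even. Both sides of \eqref{eq:G} have degree at most $m$ in $x$.
Set $x=\zeta=z_1-1$. Then $\Psi$ joins the upper leg to the site carrying $z_1$, and
\begin{align*}
G_m&=\prod_{k\ge2}r(z_k-\zeta)\cdot\widetilde G_{m-1}(y,z_1;z')\\
&=r(y-\zeta)\prod_{k\ge2}r(z_k-\zeta)\cdot Z(y,z')\,Z(z),
\end{align*}
where we used $r(z_1-y)=r(y-\zeta)$.
By \eqref{eq:Zrec} this equals $Z(x,y,z)Z(z)$.

Next set $x=z_m+1$ and $z''=(z_1,\ldots,z_{m-1})$.
The site carrying $z_m$ precedes the leg in the cyclic order, so rotation invariance and (3) give
\begin{align*}
G_m&=\prod_{k<m}r(z_k-z_m)\cdot\widetilde G_{m-1}(z_m,y;z'')\\
&=r(y-z_m)\prod_{k<m}r(z_k-z_m)\cdot Z(y,z'')\,Z(z).
\end{align*}
This is again $Z(x,y,z)Z(z)$.
By symmetry the two sides of \eqref{eq:G} agree at the $2m$ points $x=z_k\pm1$, so they are equal.
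\end{proof}

\subsection{Odd circumference}

Put
\[
Q_N=\frac{D_{N+1}D_{N-1}}{D_N^2}\qquad(N\ge1).
\]

\begin{thm}\label{thm:odd}
For odd $N$, a given vertical edge of the cylinder lies on the infinite trajectory
with probability $W_N=Q_N$.
\end{thm}

\begin{proof}
Cut the cylinder along the circle of vertical edges containing the given edge,
and regard the two halves of that edge as the legs.
The edge lies on a closed trajectory exactly when the legs are joined to each other.
By Lemma \ref{lem:T} and \eqref{eq:G}, $W_N$ is the value at $z=0$ of
\begin{equation}\label{eq:W}
W(z)=\frac{G_{N-1}(z_1,z_1;z_2,\ldots,z_N)}{Z(z)\,Z(-z)}
=\frac{Z(z_1,z_1,z_2,\ldots,z_N)\,Z(z_2,\ldots,z_N)}{Z(z_1,\ldots,z_N)^2}.
\end{equation}
By Proposition \ref{prop:odd} this value is $\pm Q_N$, and it is non-negative.
\end{proof}

\subsection{Even circumference}

For even $N$ let $w$ be the number of times the trajectory through a given vertical edge winds around
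the cylinder. It is defined up to sign.

\begin{thm}\label{thm:even}
For even $N$ we have $\mathbb{E}[w^2]=Q_N/2$.
\end{thm}

\begin{proof}
Take the edge in the first column. Add an $(N+1)$-st column with parameter $x$,
so that $z=(0,\ldots,0,x)$. By \eqref{eq:W} and \eqref{eq:top},
\begin{equation}\label{eq:Wx}
W(z)=\mp Q_N\,x^{-2}+O(x^{-3})\qquad(x\to\infty).
\end{equation}
We compute this coefficient in a second way.

Let $\sigma_*$ be the pattern which joins $2j-1$ to $2j$ and fixes $N+1$. Put
\[
W^{(h)}(x)=\chi\bigl(T(u|z)^h\sigma_*,\,T(1-u|-z)^h\sigma_*\bigr),
\]
with the legs in the first column.
This is the total weight of those configurations on a cylinder of height $2h$, capped at both ends
by $\sigma_*$, in which our edge lies on the path joining the two ends.

The transfer matrices are analytic at $x=\infty$.
At that point the new column is empty with probability one, and the second assertion of
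Lemma \ref{lem:T} applies.
The spectral gap persists near $x=\infty$.
Hence $W^{(h)}(x)\to W(z)$ uniformly near $x=\infty$ as $h\to\infty$,
and the Taylor coefficients in $1/x$ converge as well.

In the new column the weights of the two mirrors are
\[
a=-\frac2x+O(x^{-2}),\qquad b=\frac2x+O(x^{-2}),\qquad\text{with}\quad a+b=-\frac{2}{x^2}+O(x^{-3}).
\]
Fix the states of the old columns.
If the new column is empty, it is itself the path joining the two ends,
and our edge lies on a closed trajectory $\gamma$.
Let $\gamma$ cross the new column at the vertices $v_1,\ldots,v_k$, with signs
$\epsilon_1,\ldots,\epsilon_k$. Its winding number is $w_h=\sum_j\epsilon_j$.
We expand in the number of mirrors placed in the new column.
Three or more mirrors contribute $O(x^{-3})$.

A single mirror splices $\gamma$ into the path if and only if it is placed at some $v_j$.
These terms contribute $-2k/x^2+O(x^{-3})$.

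Two mirrors at given vertices contribute
\[
4x^{-2}\bigl(F_{\rm I,I}-F_{\rm I,II}-F_{\rm II,I}+F_{\rm II,II}\bigr)+O(x^{-3}),
\]
where $F$ is the indicator that our edge lies on the path, and the subscripts are the types of the mirrors.
Unless both vertices lie on $\gamma$, the four values of $F$ are equal and the bracket vanishes.
Suppose that the vertices are $v_i$ and $v_j$. They divide $\gamma$ into two arcs.
Then $F=0$ for exactly one choice of mirrors, namely the one which joins the part of the column between
$v_i$ and $v_j$ at both ends to the arc containing our edge.
If $\epsilon_i=\epsilon_j$, this arc meets the column from opposite sides at its two ends,
and the two mirrors have the same type.
If $\epsilon_i=-\epsilon_j$, it meets the column from the same side, and the types differ.
So the bracket equals $-\epsilon_i\epsilon_j$.

Adding up, the coefficient of $x^{-2}$ in $W^{(h)}$ is
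\[
-2\,\mathbb{E}\Bigl[k+2\sum_{i<j}\epsilon_i\epsilon_j\Bigr]=-2\,\mathbb{E}[w_h^2].
\]
Consider the nearest blocking rows above and below our edge on the infinite cylinder of circumference $N$.
Their distance has exponential tails and bounds $|w_h|$, and $w_h=w$ once both rows are included.
Thus $\mathbb{E}[w_h^2]\to\mathbb{E}[w^2]$.
Comparison with \eqref{eq:Wx} gives $2\,\mathbb{E}[w^2]=\pm Q_N$, and both quantities are non-negative.
\end{proof}

\noindent{\it Example.}
We have $W_3=7/9$ and $W_5=2149/3025$, while $\mathbb{E}[w^2]$ equals $3/2$ for $N=2$
and $165/98$ for $N=4$.
For $N=3$ this is easy to see directly.
The fixed points of the two half-cylinders are independent and uniform.
If they coincide, the infinite trajectory uses one of the three edges, and otherwise it uses all of them.
Hence $W_3=\frac13\cdot\frac13+\frac23$.

\section{Asymptotic behavior}\label{sec:asym}

\subsection{Orthogonal polynomials}

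Set
\[
H_{2n}=\det_{0\le i,j<n}(2i+2j+1)!,\qquad H_{2n+1}=\det_{0\le i,j<n}(2i+2j+3)!.
\]
These are Hankel determinants of the even moments of the weights $\omega(t)=te^{-t}$ and
$t^2\omega(t)$ on $(0,\infty)$, so they are positive. By \eqref{eq:D},
\begin{equation}\label{eq:DH}
D_N=H_N\Big/\prod_{k=0}^{N-1}k!.
\end{equation}
Let $P_n(t)=\kappa_nt^{2n}+\cdots$, with $\kappa_n>0$, be the even polynomials which are orthonormal
with respect to $\omega$.
The determinant formula for orthogonal polynomials gives
$\kappa_n^2=H_{2n}/H_{2n+2}$ and $|P_n(0)|=\kappa_nH_{2n+1}/H_{2n}$. Therefore
\begin{align}
1/Q_N&=N\,P_n(0)^2&&(N=2n+1),\label{eq:Qodd}\\
Q_{N-1}Q_N^2Q_{N+1}&=\frac{D_{N+2}D_{N-2}}{D_N^2}
=\frac{\kappa_{n-1}^2/\kappa_n^2}{(N-1)N^2(N+1)}&&(N=2n).\label{eq:Qeven}
\end{align}

The inequality in the next lemma is an instance of \cite[Theorem 7.2]{Sz}.

\begin{lem}\label{lem:sz}
We have $P_n(t)^2e^{-t}\le P_n(0)^2$ for $t\ge0$, and
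\[
P_n(0)^2=\int_0^\infty P_n(t)^2e^{-t}\,dt.
\]
\end{lem}

\begin{proof}
Write $P_n(s)=\kappa_n\prod_j(s^2-t_j^2)$ with $t_j>0$. Differentiating $P_n(s)^2e^{-s}$ gives
\[
P_n(0)^2-P_n(t)^2e^{-t}=\int_0^tP_n(s)^2e^{-s}ds-4\sum_j\int_0^t\frac{P_n(s)^2\omega(s)}{s^2-t_j^2}\,ds.
\]
Each integral in the sum vanishes for $t=\infty$ by orthogonality, which proves the identity.
Its integrand changes sign only once, from negative to positive,
so the integral is non-positive for every $t$. This proves the inequality.
\end{proof}

\subsection{Meixner-Pollaczek polynomials}

Let $\phi_k$ be the orthonormal polynomials for the probability measure
$d\mu=2x\,dx/\sinh\pi x$ on $\mathbb{R}$.
They are Meixner-Pollaczek polynomials, with the recurrence \cite[\S9.7]{KLS}
\[
x\phi_k=\sqrt{A_{k+1}}\,\phi_{k+1}+\sqrt{A_k}\,\phi_{k-1},\qquad A_k=k(k+1)/4.
\]
Put $d\nu_N=\phi_{N-1}^2\,d\mu$.

\begin{lem}\label{lem:MP}
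We have
\[
\int\frac{d\nu_N}{1+x^2}\le\frac2N,\qquad
\int\frac{\arctan|x|}{|x|}\,d\nu_N=\frac{\log N+O(1)}{N}.
\]
\end{lem}

\begin{proof}
Let $y\ge1$. The Stieltjes transform of $\nu_N$ at $iy$ is a diagonal entry of the resolvent of
the Jacobi matrix. Hence
\[
y\int\frac{d\nu_N}{x^2+y^2}=\frac{1}{y+\alpha_{N-1}+\beta_N},
\]
where
\[
\alpha_0=0,\qquad \alpha_k=\frac{A_k}{y+\alpha_{k-1}},\qquad \beta_k=\frac{A_k}{y+\beta_{k+1}}.
\]
The moment problem for $\mu$ is determinate.
So the continued fraction for $\beta_k$ converges, and it may be truncated with arbitrary
non-negative terminal values.
The recursions preserve the inequalities
\[
\frac{k+1}2-y\le\alpha_k\le\frac{k+1}2,\qquad \frac k2-y\le\beta_k\le\frac k2.
\]
Indeed, each upper bound follows at once from the neighboring lower bound.
The lower bounds follow from the neighboring upper bounds, because
\[
\Bigl(y+\frac k2\Bigr)\Bigl(\frac{k+1}2-y\Bigr)\le A_k,\qquad
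\Bigl(y+\frac{k+1}2\Bigr)\Bigl(\frac k2-y\Bigr)\le A_k.
\]
Since also $\alpha_k,\beta_k\ge0$, we obtain
\[
\frac1{y(N+y)}\le\int\frac{d\nu_N}{x^2+y^2}\le\frac1{y\max(y,N-y)}.
\]
Taking $y=1$ gives the first assertion, and integrating over $y\in[1,\infty)$ gives the second.
\end{proof}

\subsection{Comparison of the two weights}

\begin{thm}\label{thm:asym}
As $N\to\infty$,
\[
Q_N\sim\frac{\pi^2}{2\log N}\quad(N\text{ odd}),\qquad
Q_N\sim\frac{\log N}{2}\quad(N\text{ even}).
\]
\end{thm}

\begin{proof}
Let $N=2n+1$ and $\ell=NP_n(0)^2=1/Q_N$.
Below, integrals in $t$ are over $(0,\infty)$, and $C$ denotes absolute constants.

Put $\omega_0(t)=t/(2\sinh t)$, so that $\omega_0-\omega=\omega_0e^{-2t}$.
Let $V_n(t)=\lambda_nt^{2n}+\cdots$, with $\lambda_n>0$, be the even orthonormal polynomials for $\omega_0$.
Then $V_n^2\omega_0\,dt$ is the law of $t=\pi|x|$ under $\nu_N$.
Lemma \ref{lem:sz}, the Cauchy-Schwarz inequality and Lemma \ref{lem:MP} give
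\begin{equation}\label{eq:err}
\mathcal{E}:=\int|P_nV_n|(\omega_0-\omega)\,dt
\le|P_n(0)|\int|V_n|\,\omega_0e^{-3t/2}\,dt\le\frac{C\sqrt\ell}{N}.
\end{equation}
By orthogonality,
\begin{equation}\label{eq:lead}
\int P_nV_n\,\omega\,dt=\frac{\lambda_n}{\kappa_n},\qquad
\int P_nV_n\,\omega_0\,dt=\frac{\kappa_n}{\lambda_n}.
\end{equation}
The sum of these two numbers is at least $2$. Consequently
\begin{equation}\label{eq:hell}
\begin{split}
\int\bigl(P_n\sqrt\omega-V_n\sqrt{\omega_0}\bigr)^2dt
&=2-2\int P_nV_n\sqrt{\omega\omega_0}\,dt\\
&\le\int P_nV_n\bigl(\sqrt{\omega_0}-\sqrt\omega\bigr)^2dt\le\mathcal{E}.
\end{split}
\end{equation}

Fix $0<\eta<1$. Put $g(t)=1/\max(t,\eta)$ and
\[
I=N\int g\,P_n^2\,\omega\,dt,\qquad J=N\int g\,V_n^2\,\omega_0\,dt.
\]
Lemma \ref{lem:sz} shows that $(1-\eta)\ell\le I\le\ell$. Since
\[
\Bigl|\,g(\pi|x|)-\frac2{\pi^2}\frac{\arctan|x|}{|x|}\Bigr|\le\frac{C}{\eta(1+x^2)},
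\]
Lemma \ref{lem:MP} shows that $J=(2/\pi^2)\log N+O(1/\eta)$.
By the triangle inequality in $L^2(g\,dt)$, \eqref{eq:hell} and \eqref{eq:err},
\[
|\sqrt I-\sqrt J|\le\sqrt{N\mathcal{E}/\eta}\le C\eta^{-1/2}\ell^{1/4}.
\]
It follows first that $\ell\to\infty$, and then that $I/J\to1$.
Thus all limit points of $\ell/\log N$ lie between $2/\pi^2$ and $2/(\pi^2(1-\eta))$.
Letting $\eta\to0$ proves the assertion for odd $N$.

We now know that $\mathcal{E}\to0$, so $\kappa_n/\lambda_n\to1$ by \eqref{eq:lead}.
For $N=2n$ the recurrence for $\phi_k$ gives
\[
\lambda_{n-1}^2/\lambda_n^2=\pi^4A_{N-1}A_N=\frac{\pi^4}{16}(N-1)N^2(N+1).
\]
By \eqref{eq:Qeven}, $Q_{N-1}Q_N^2Q_{N+1}\to\pi^4/16$,
and the assertion for even $N$ follows from the odd case.
\end{proof}

\section{The escape probability in the plane}\label{sec:plane}

Consider the mirror model on $\Z^2$ with the weights $a(u)$, $b(u)$, $c(u)$.
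Let $\gamma$ be the trajectory through the edge from $(0,0)$ to $(0,1)$.
For an integer $R\ge1$ let $\vartheta(R)$ be the probability that $\gamma$ is not contained in $[-R,R]^2$.

\begin{thm}\label{thm:plane}
For every $0<u<1$, and in particular when each of the two mirrors has probability $4/9$, we have
\[
\vartheta(R)\ge\frac{D_{2R+2}\,D_{2R}}{D_{2R+1}^2}\quad(R\ge1),\qquad
\liminf_{R\to\infty}\,\vartheta(R)\log R\ge\frac{\pi^2}{2}.
\]
In particular $\mathbb{E}[\log\operatorname{diam}\gamma]=\infty$.
\end{thm}

\begin{proof}
As in \cite{KS}, embed the box $[-R,R]^2$ in the cylinder of circumference $2R+1$,
and use the same mirrors at its vertices in the plane and on the cylinder.
If $\gamma$ is contained in the box, it is a closed trajectory of the cylinder too.
Hence $\vartheta(R)\ge W_{2R+1}$, and Theorems \ref{thm:odd} and \ref{thm:asym} apply.
The last assertion follows from $\sum_k\vartheta(2^k)=\infty$.
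\end{proof}

\begin{rem}
On a cylinder of odd circumference, two vertical edges whose vertical distance tends to infinity lie on
the same trajectory with limiting probability $W_N^2\sim\pi^4/(4\log^2N)$.
Indeed, closed trajectories are confined between blocking rows, and whether an edge lies on the infinite
trajectory is decided between the two nearest blocking rows.
The power $2$ of the logarithm is the one predicted in \cite{NSSO} for the two-point function in the plane.
\end{rem}

\begin{rem}
Although $W_N\to0$, this does not imply $\vartheta(R)\to0$.
To conclude that all rays in the plane are periodic, one would have to show that a ray which travels a
distance of order $N$ lies on the infinite trajectory of the cylinder with probability bounded below.
We have not been able to prove this.
\end{rem}

\begin{thebibliography}{NSSO}

\bibitem[DZ1]{DZ1} P.~Di Francesco and P.~Zinn-Justin,
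The quantum Knizhnik-Zamolodchikov equation, generalized Razumov-Stroganov sum rules and extended
Joseph polynomials, J. Phys. A {\bf 38} (2005), L815--L822.

\bibitem[DZ2]{DZ2} P.~Di Francesco and P.~Zinn-Justin,
Inhomogeneous model of crossing loops and multidegrees of some algebraic varieties,
Comm. Math. Phys. {\bf 262} (2006), 459--487.

\bibitem[DZZ]{DZZ} P.~Di Francesco, P.~Zinn-Justin and J.-B.~Zuber,
Sum rules for the ground states of the $O(1)$ loop model on a cylinder and the XXZ spin chain,
J. Stat. Mech. (2006), P08011.

\bibitem[EGH]{EGH} D.~Elboim, A.~Gloria and F.~Hern\'andez,
Diffusivity of the Lorentz mirror model in high dimensions, preprint, 2025.

\bibitem[G]{G} G.~Grimmett, {\it Percolation}, 2nd ed., Springer, 1999.

\bibitem[GN]{GN} J.~de Gier and B.~Nienhuis,
Brauer loops and the commuting variety, J. Stat. Mech. (2005), P01006.

\bibitem[GNP]{GNP} J.~de Gier, B.~Nienhuis and A.~Ponsaing,
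Exact spin quantum Hall current between boundaries of a lattice strip,
Nuclear Phys. B {\bf 838} (2010), 371--390.

\bibitem[IP]{IP} Y.~Ikhlef and A.~Ponsaing,
Finite-size left-passage probability in percolation, J. Stat. Phys. {\bf 149} (2012), 10--36.

\bibitem[JRS]{JRS} J.~L.~Jacobsen, N.~Read and H.~Saleur,
Dense loops, supersymmetry, and Goldstone phases in two dimensions,
Phys. Rev. Lett. {\bf 90} (2003), 090601.

\bibitem[KLS]{KLS} R.~Koekoek, P.~A.~Lesky and R.~F.~Swarttouw,
{\it Hypergeometric orthogonal polynomials and their $q$-analogues}, Springer, 2010.

\bibitem[KP]{KP} M.~Kasatani and V.~Pasquier,
On polynomials interpolating between the stationary state of a $O(n)$ model and a Q.H.E. ground state,
Comm. Math. Phys. {\bf 276} (2007), 397--435.

\bibitem[KS]{KS} G.~Kozma and V.~Sidoravicius,
Lower bound for the escape probability in the Lorentz mirror model on $\Z^2$,
Israel J. Math. {\bf 209} (2015), 683--685.

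\bibitem[KT]{KT} M.~Kasatani and Y.~Takeyama,
The quantum Knizhnik-Zamolodchikov equation and non-symmetric Macdonald polynomials,
Funkcial. Ekvac. {\bf 50} (2007), 491--509.

\bibitem[KZ1]{KZ1} A.~Knutson and P.~Zinn-Justin,
A scheme related to the Brauer loop model, Adv. Math. {\bf 214} (2007), 40--77.

\bibitem[KZ2]{KZ2} A.~Knutson and P.~Zinn-Justin,
The Brauer loop scheme and orbital varieties, J. Geom. Phys. {\bf 78} (2014), 80--110.

\bibitem[Li]{Li} L.~Li,
Polynomial bound for the localization length of Lorentz mirror model on the 1D cylinder,
preprint, 2020.

\bibitem[MN]{MN} S.~Mitra and B.~Nienhuis,
Exact conjectured expressions for correlations in the dense $O(1)$ loop model on cylinders,
J. Stat. Mech. (2004), P10006.

\bibitem[MNR]{MNR} M.~J.~Martins, B.~Nienhuis and R.~Rietman,
Intersecting loop model as a solvable super spin chain, Phys. Rev. Lett. {\bf 81} (1998), 504--507.

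\bibitem[NSSO]{NSSO} A.~Nahum, P.~Serna, A.~M.~Somoza and M.~Ortu\~no,
Loop models with crossings, Phys. Rev. B {\bf 87} (2013), 184204.

\bibitem[OA]{OA} OpenAI,
Square-lattice FK interfaces and nested loops for $1\le q<4$, preprint, 2026,
github.com/openai/math.

\bibitem[OP]{OP} A.~L.~Owczarek and T.~Prellberg,
The collapse point of interacting trails in two dimensions from kinetic growth simulations,
J. Stat. Phys. {\bf 79} (1995), 951--967.

\bibitem[RC]{RC} Th.~W.~Ruijgrok and E.~G.~D.~Cohen,
Deterministic lattice gas models, Phys. Lett. A {\bf 133} (1988), 415--418.

\bibitem[Ry]{Ry} K.~Ryan,
The Manhattan and Lorentz mirror models: a result on the cylinder with low density of mirrors,
J. Stat. Phys. {\bf 185} (2021).

\bibitem[Sz]{Sz} G.~Szeg\H{o}, {\it Orthogonal polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem[Zh]{Zh} W.~Zhou,
An exact strip observable and the half-plane one-arm probability for critical bond percolation on the
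square lattice, arXiv:2609.18421.

\end{thebibliography}

\end{document}
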